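\documentclass[a4paper, 11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newtheorem{te}{Theorem}[section]
\newtheorem{prop}[te]{Proposition}
\newtheorem{pb}[te]{Problem}
\newtheorem{co}[te]{Corollary}
\newtheorem{lemme}[te]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\newtheorem{ex}[te]{Example}
\theoremstyle{remark}
\newtheorem{rque}[te]{Remark}
\newcommand{\db}{d_{\mathrm{bi}}}
\title{On bi-invariant word metrics for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We classify torsion-free hyperbolic groups up to quasi-isometry of their bi-invariant word metrics. All the non-elementary ones are bi-Lipschitz equivalent, by bijections that respect multiplication up to a bounded error. The case of free groups answers questions of K\k{e}dra--Libman and of Leitner--Vigolo. Along the way, we construct globally stable cylinders in every torsion-free hyperbolic group.
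\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a group generated by a set $S$. For $g\in G$, let $\Vert g\Vert$ be the least number of conjugates of elements of $S^{\pm1}$ whose product is $g$. The metric $\db(g,h)=\Vert g^{-1}h\Vert$ is invariant under left and right translations, and is called the \emph{bi-invariant word metric}. When $G$ is finitely generated we take $S$ finite, and the metric is then well defined up to bi-Lipschitz equivalence. For the free group $F_\infty$ of countable rank we take $S$ to be a basis.

The geometry of these metrics was studied by Brandenbursky, Gal, K\k{e}dra and Marcinkowski \cite{BGKM16}. Since multiplication is Lipschitz, they also provide basic examples of coarse groups in the sense of Leitner and Vigolo \cite{LV22}. A \emph{coarse homomorphism} is a coarsely Lipschitz map $f$ such that $\db(f(gh),f(g)f(h))$ is bounded. It is a \emph{coarse isomorphism} if some coarse homomorphism inverts it up to bounded distance. The classification problem already arises for free groups.

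\begin{pb}\label{problem}
Let $m>n\geq2$. Are $F_m$ and $F_n$ quasi-isometric for their bi-invariant word metrics? Are they coarsely isomorphic?
\end{pb}

The first question, due to Jaspars, is the subject of a paper of K\k{e}dra and Libman \cite{KL24}. They prove that a homomorphism between free groups of finite rank is a quasi-isometry only if it is an isomorphism, and they leave open the case of arbitrary maps. The second question is asked in \cite{LV22}. We answer both affirmatively, and we show that the phenomenon extends well beyond free groups.

\subsection*{Main result (see Theorem \ref{main})}
\emph{All non-elementary torsion-free hyperbolic groups are bi-Lipschitz equivalent and coarsely isomorphic for their bi-invariant word metrics.}

\medskip

The strategy comes from Andr\'e's work on Tarski's problem \cite{And19}. Extending a lemma of Sacerdote \cite{Sac73}, Andr\'e shows that a hyperbolic group has the same $\forall\exists$-theory as certain of its HNN extensions. The reason is that the terms of a \emph{test sequence}, whose translates overlap very little, imitate the stable letter. He then compares two groups by extending both until they become isomorphic. We follow the same two steps. The new point in the first step is that a test sequence can be \emph{bounded} for $\db$. All its terms can then be used at once, and the group absorbs infinitely many stable letters.

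\subsection*{Absorbing a free factor}

We need to work with sets of words that are not groups. An \emph{alphabet} is a finite or countable set $A$ with a fixed-point-free involution $a\mapsto a^{-1}$. The reduced words over $A$ form a free group $F(A)$, which we equip with the metric $\db$ defined by $A$. When we say that a concatenation $uv$ belongs to a set of words, we mean literally, without cancellation.

\begin{de}
A \emph{language} is a non-empty set $L$ of reduced words that is closed under inversion and under taking factors, i.e.\ contiguous subwords. It is \emph{regular} if its alphabet is finite and it is accepted by a finite automaton. It is \emph{irreducible} if for all $u,v\in L$ there is a word $c$ with $ucv\in L$. A word $w\in L$ is \emph{synchronizing} if $xw\in L$ and $wy\in L$ imply $xwy\in L$.
\end{de}

\begin{de}
A map $f$ from a language $L$ to a group with a bi-invariant word metric is \emph{local} if the quantities
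\[\db(f(uv),f(u)f(v)),\qquad \db(f(u^{-1}),f(u)^{-1}),\qquad \Vert f(a)\Vert\]
are bounded, for $uv\in L$ and for letters $a\in L$. Two languages are \emph{equivalent}, written $L\simeq L'$, if there are local maps $L\to L'$ and $L'\to L$ that are inverse to each other up to bounded distance.
\end{de}

For $n\leq\infty$, add $n$ new letters and their inverses to the alphabet of $L$. We denote by $L\ast F_n$ the language of reduced words all of whose factors without new letters belong to $L$.

\begin{te}\label{absorb}
If $L$ is an irreducible regular language with a synchronizing letter, then $L\simeq L\ast F_\infty$.
\end{te}

Applied to $L=F_n$, this already solves Problem \ref{problem} (see Corollary \ref{free}). By an induction on finite monoids, we deduce the following result.

\begin{te}\label{languages}
Every infinite irreducible regular language is equivalent to $F_\infty$.
\end{te}

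\subsection*{Stable representatives}

To pass from a hyperbolic group to a language, we need normal forms that agree along the legs of every triangle, apart from a bounded number of letters. Given a homomorphism $\pi:F(A)\to G$ and a set-theoretic section $\sigma$ of $\pi$, let $\omega(x,z)$ be the path from $x$ to $z$ labelled by $\sigma(x^{-1}z)$. Its vertices are the points $x\pi(w)$, where $w$ runs over the prefixes of the label.

\begin{te}\label{stable}
Let $G$ be a torsion-free hyperbolic group. There are a finite alphabet $A$, a homomorphism $\pi:F(A)\to G$ and a section $\sigma$ with the following properties, where distances are measured in the usual word metric.
\begin{enumerate}
\item The paths $\omega(x,z)$ are uniform quasi-geodesics, and $\sigma(g^{-1})=\sigma(g)^{-1}$.
\item For every $r$ there is $N$ such that, if initial subpaths of $\omega(z,x)$ and $\omega(z,y)$ end within distance $r$ of each other, then they become the same sequence of labelled edges after at most $N$ edges are deleted from each.
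\item The set of words $\sigma(G)$ is accepted by a finite automaton.
\end{enumerate}
\end{te}

Rips and Sela \cite{RS95} constructed canonical representatives adapted to a given finite set of triangles, and asked whether the underlying cylinders can be made stable for all triangles at once. Such cylinders were obtained by Lazarovich and Sageev \cite{LS24} for cubulated hyperbolic groups, and by Petyt, Spriano and Zalloum \cite{PSZ25} for residually finite ones. We know of no earlier construction without residual finiteness, and a torsion-free hyperbolic group that is not residually finite has recently been announced \cite{OAI26}.

\begin{co}\label{cylinders}
Every torsion-free hyperbolic group $G$ has globally stable cylinders. That is, there is a $G$-equivariant family of sets $C(x,y)=C(y,x)$ such that:
\begin{itemize}
\item $C(x,y)$ contains every geodesic from $x$ to $y$, and lies in a uniformly bounded neighbourhood of each;
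\item in the ball of centre $z$ and radius the Gromov product $(x|y)_z$, the sets $C(z,x)$ and $C(z,y)$ agree outside a bounded number of balls of bounded radius.
\end{itemize}
\end{co}

\subsection*{Classification of torsion-free hyperbolic groups}

Here is the precise form of our main result.

\begin{te}\label{main}
Let $G$ and $G'$ be torsion-free hyperbolic groups, with their bi-invariant word metrics. The following four assertions are equivalent.
\begin{enumerate}
\item $G$ and $G'$ are quasi-isometric.
\item $G$ and $G'$ are coarsely isomorphic.
\item Some bi-Lipschitz bijection $G\to G'$ is a coarse isomorphism.
\item $G$ and $G'$ are both trivial, both infinite cyclic, or both non-elementary.
\end{enumerate}
Moreover, if $G$ is non-elementary, then $(3)$ holds with $F_\infty$ in place of $G'$.
\end{te}

\begin{ex}
The groups $F_2$ and $F_3$, the fundamental groups of closed hyperbolic manifolds of dimension at least $2$, and the infinite torsion-free hyperbolic groups with property (T) are all bi-Lipschitz equivalent for $\db$.
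\end{ex}

\begin{rque}
We do not treat groups with torsion. For instance, we do not know whether $\mathrm{PSL}_2(\mathbb{Z})$ is coarsely isomorphic to $F_2$.
\end{rque}

\subsection{Outline of the proof of Theorem \ref{main}}

In Section \ref{sabsorb} we use a bounded test sequence to make room for new letters, and we free these letters from their context by a back-and-forth argument. Maps of free groups that exchange non-overlapping subwords were used earlier by Hartnick and Schweitzer \cite{HS16}.

In Section \ref{slanguages} we cut the words of a regular language at synchronizing factors, until only free letters remain. The two-sided states used there are a form of Sch\"utzenberger's bimachines \cite{Sch61}.

In Section \ref{sstable} we prove Theorem \ref{stable}. Segments without a short period serve as markers, as in Krieger's marker lemma \cite{Kri82}. We decide whether a geodesic contains a marker by means of chains of shadows. This device adapts the forcing sequences of \cite{BBFS19}, and is also related to the nested covers of \cite{BDS07}. Our markers may overlap along almost their whole length, which is why no finite-index subgroup is needed. Section \ref{smain} combines these results.

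\section{Preliminaries}

\subsection{Bi-invariant metrics and local maps}

By bi-invariance, replacing one factor of a product by an element at distance $D$ moves the product by $D$. In particular, an \emph{edit} of a word, i.e.\ the insertion or deletion of one letter, moves it by $1$.

\begin{lemme}\label{local}
Let $f$ be a local map on a language $L$. There is a constant $C$ such that, for all $w_1,\ldots,w_n\in L$,
\[\Vert f(w_1)\cdots f(w_n)\Vert\leq C\,(n+\Vert w_1\cdots w_n\Vert).\]
\end{lemme}

\begin{proof}
Let $D$ bound the three quantities in the definition of a local map. Then $\Vert f(1)\Vert\leq D$.

Suppose first that $w_1\cdots w_n=1$ in the free group. Some $w_i$ cancels completely against its two neighbours, since otherwise the product would be non-trivial. Thus $w_{i-1}=w'p$, $w_i=p^{-1}s^{-1}$ and $w_{i+1}=sw''$, where $p$ or $s$ is empty if the corresponding neighbour is missing. Replacing these words by $w'$ and $w''$ reduces $n$, and moves the product of the images by at most $6D$. By induction, this product has norm at most $6Dn$.

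Next, any word of norm $k$, reduced or not, becomes trivial after at most $k$ letters are deleted (see \cite{BGKM16}). Indeed, this is clear for a product of $k$ conjugates of letters, and the property survives the insertion or removal of a factor $aa^{-1}$. For a removal, if exactly one of the two letters was deleted, delete instead the letter that cancelled against the other one.

Deleting $k$ letters from $w_1\cdots w_n$ leaves at most $n+k$ words of $L$ with trivial product, and moves the product of the images by at most $3Dk$. The first case now applies.
\end{proof}

It follows that local maps are coarsely Lipschitz, that compositions of local maps are local, and that $\simeq$ is transitive. It also follows that a local map defined on a whole free group is a coarse homomorphism.

\begin{lemme}\label{matching}
A countable bipartite graph in which every vertex has infinitely many neighbours has a perfect matching. If an involution of the graph preserves each side and fixes no vertex, the matching can be chosen invariant.
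\end{lemme}

\begin{proof}
Enumerate the vertices. At each step, match the first unmatched vertex with an unmatched neighbour. If there is an involution, match their images as well.
\end{proof}

\subsection{Regular languages}

A set of words over a finite alphabet $A$ is accepted by a finite automaton if and only if it is a union of fibres of a homomorphism from the free monoid $A^*$ to a finite monoid. In an irreducible regular language, the word $c$ with $ucv\in L$ can therefore be chosen of bounded length: replace it by a shortest word in the same fibre.

We will also use that a word of $L$ with a synchronizing factor is synchronizing, and that the inverse of a synchronizing word is synchronizing.

\subsection{Hyperbolic groups}\label{hyp}

Let $G$ be a torsion-free hyperbolic group, with a word metric $d$. Write $|g|=d(1,g)$ and $(x|y)_o=\frac12(d(o,x)+d(o,y)-d(x,y))$. Fix an integer $\delta\geq1$ such that
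\[(x|z)_o\geq\min\{(x|y)_o,(y|z)_o\}-\delta\]
for all $o,x,y,z$, and such that every geodesic from $x$ to $z$ has a vertex within $(x|z)_o+2\delta$ of $o$.

We use the following standard facts (see \cite{BH99}). Uniform quasi-geodesics are uniformly Hausdorff close to geodesics. Every non-trivial element lies in a unique maximal cyclic subgroup, which is malnormal and quasi-isometrically embedded. Given finitely many pairwise non-conjugate maximal cyclic subgroups, there is a function $\Delta$ such that the $r$-neighbourhoods of two distinct left cosets of these subgroups meet in a set of diameter at most $\Delta(r)$.

For an integer $\ell$, write $z\sim_\ell z'$ if $\min\{(z|a)_1,\ell\}=\min\{(z'|a)_1,\ell\}$ for all $a\in G$. This relation has finitely many classes, which is a form of Cannon's finiteness of cone types \cite{Can84}. Indeed, suppose that $d(z,\cdot)-|z|$ and $d(z',\cdot)-|z'|$ agree on the ball of radius $\ell+3\delta$ about $1$. Then $z=z'$ or $(z|z')_1\geq\ell+3\delta$. If $(z|a)_1<\ell$, geodesics from $a$ to $z$ and to $z'$ both meet that ball, and so $(z|a)_1=(z'|a)_1$.

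\section{Proof of Theorem \ref{absorb}}\label{sabsorb}

\subsection{Freeing synchronizing letters}

Let $Q$ be a set of letters closed under inversion. We denote by $L_Q$ the set of words of $L$ with no letter in $Q$. We denote by $L^Q$ the set of reduced words whose factors with no letter in $Q$ belong to $L_Q$. Thus $L\subset L^Q$. A \emph{block} is a reduced word $qwq'$ with $q,q'\in Q$ and $w\in L_Q$.

\begin{prop}\label{freeing}
Suppose that the letters of $Q$ are synchronizing in $L$. Suppose also that there is $D$ such that, for every block $qwq'$, infinitely many blocks $qw'q'\in L$ satisfy $\db(w,w')\leq D$. Then $L\simeq L^Q$.
\end{prop}

\begin{proof}
Form a bipartite graph with all blocks on one side and the blocks of $L$ on the other. Join $qwq'$ to $qw'q'$ when $\db(w,w')\leq D$. By assumption, every vertex on either side has infinitely many neighbours. No non-empty reduced word equals its inverse. Lemma \ref{matching} therefore gives a bijection $\beta$ from the set of all blocks to the set of blocks of $L$ that commutes with inversion.

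Write a word of $L^Q$ as $w=w_0q_1w_1\cdots q_nw_n$, with $q_i\in Q$ and $w_i\in L_Q$. If $n=0$, set $f(w)=w$. Otherwise set
\[f(w)=w'_0q_1w'_1\cdots q_nw'_n,\qquad\text{where } q_iw'_iq_{i+1}=\beta(q_iw_iq_{i+1})\text{ for }0<i<n.\]
The end pieces $w'_0$ and $w'_n$ are chosen in $L_Q$, within $D$ of $w_0$ and $w_n$, so that $w'_0q_1$ and $q_nw'_n$ lie in $L$. They exist by the assumption applied to $q_1w_0q_1$ and $q_nw_nq_n$. Since the $q_i$ are synchronizing, $f(w)\in L$. Define $f':L\to L^Q$ in the same way from $\beta^{-1}$, leaving the end pieces unchanged.

Both maps move each piece by at most $D$. Cutting a word in two affects the treatment only of the end pieces and of the piece that is cut. Inverting it affects only the treatment of the end pieces. Hence $f$ and $f'$ are local. Finally, $f\circ f'$ and $f'\circ f$ change only the two end pieces, each by at most $D$.
\end{proof}

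\begin{co}\label{freeing2}
If the letters of $Q$ are synchronizing in $L$, then $L\ast F_\infty\simeq L_Q\ast F_\infty$.
\end{co}

\begin{proof}
The letters of $Q$ remain synchronizing in $L\ast F_\infty$. Given a block $qwq'$ for this language, $qtwt'q'$ belongs to $L\ast F_\infty$ for infinitely many pairs of new letters $t,t'$. So Proposition \ref{freeing} applies with $D=2$. Up to renaming letters, $(L\ast F_\infty)^Q$ is $L_Q\ast F_\infty$.
\end{proof}

\subsection{Bounded test sequences}

\begin{de}
Let $q$ be a synchronizing letter of $L$. A \emph{bounded test sequence} is a sequence $(u_i)_{i\geq1}$ of words of $L$ such that:
\begin{enumerate}
\item every $u_i$ begins with $q$ and ends with $q^{-1}$;
\item the words $u_i^{\pm1}$ are pairwise distinct, and in any word, two distinct occurrences of these words are disjoint;
\item the norms $\Vert u_i\Vert$ are bounded.
\end{enumerate}
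\end{de}

\begin{lemme}\label{test}
An irreducible language with a synchronizing letter $q$ has a bounded test sequence.
\end{lemme}

\begin{proof}
By irreducibility, $L$ contains words $qbq^{-1}$ and $q^{-1}cq$ in which $b$ and $c$ do not contain $q^{\pm1}$. The words $b$ and $c$ are non-empty, so they differ from their inverses. For a string of signs $s=\varepsilon_1\cdots\varepsilon_n$ of odd length, the word
\[u(s)=(qb^{\varepsilon_1}q^{-1})\,c^{\varepsilon_2}\,(qb^{\varepsilon_3}q^{-1})\cdots(qb^{\varepsilon_n}q^{-1})\]
belongs to $L$ by synchronization. Its inverse is $u(\bar s)$, where $\bar s$ is obtained by reversing $s$ and changing all signs. Set
\[s_i={+}{+}\,({+}{-})^i\,{+}\,({+}{-})^i\qquad\text{and}\qquad u_i=u(s_i).\]
With $v=qbq^{-1}c^{-1}$, we have $u_i=qbq^{-1}c\cdot v^i(qbq^{-1})v^{-i}$. This gives (1) and (3).

Suppose that two occurrences meet. Their intersection begins with $q$ and ends with $q^{-1}$, so it is $u(s)$ for a string $s$ of odd length. All the $s_i$ and $\bar s_i$ begin with $+$ and end with $-$. Hence so does $s$, which therefore has two equal consecutive signs. But $s_i$ has no factor ${-}{-}$, and $\bar s_j$ has no factor ${+}{+}$. After inverting if necessary, the two occurrences are thus of $u_i$ and $u_j$.

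Now $s$ is a prefix of $s_i$ or $s_j$ ending with $-$, so it begins with ${+}{+}{+}$. This factor occurs in $s_i$ and $s_j$ only at the beginning. So the two occurrences start at the same place, and one of $s_i,s_j$ is a prefix of the other. The position of the factor ${-}{+}{+}$ shows that $i=j$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{absorb}]
Let $(u_i)$ be a bounded test sequence. By (1) and synchronization, replacing an occurrence of one of the $u_i^{\pm1}$ by another does not affect membership in $L$. Take new letters $t_i$, for $i\geq1$. Let $L^+$ be the language of words that become words of $L$ when each $t_i^{\pm1}$ is replaced by $u_1^{\pm1}$. Define $f:L^+\to L$ by the simultaneous replacements
\[t_i^{\pm1}\longmapsto u_{2i-1}^{\pm1},\qquad u_i^{\pm1}\longmapsto u_{2i}^{\pm1}.\]
By (2), this is well defined, and the occurrences of test words in $f(w)$ are exactly those just written. The same holds for the reverse replacements, so $f$ is a bijection. Cutting a word destroys at most one occurrence, and by (3) each replacement moves the word by a bounded amount. So $f$ and $f^{-1}$ are local, and $L\simeq L^+$.

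The letters $t_i^{\pm1}$ are synchronizing in $L^+$. Let $Q$ consist of those of odd index and $Q'$ of those of even index. Let $twt'$ be a block, with $t,t'\in Q$ and $w\in L^+_Q$. Since $L$ is irreducible and regular, there are words $c_1,c_2,c_3\in L$ of bounded length such that
\[t\,c_1\,t_{2j}\,c_2\,w\,c_3\,t'\in L^+\qquad\text{for every }j.\]
Proposition \ref{freeing} gives $L^+\simeq L^+_Q\ast F_\infty$. Corollary \ref{freeing2}, applied to $Q'$, gives $L^+_Q\ast F_\infty\simeq L\ast F_\infty$.
\end{proof}

\begin{co}\label{free}
For every $n\geq2$, the groups $F_n$ and $F_\infty$ are coarsely isomorphic.
\end{co}

\begin{proof}
The language $F_n$ is regular and irreducible, and all its letters are synchronizing. Apply Theorem \ref{absorb} and Lemma \ref{local}.
\end{proof}

\section{Proof of Theorem \ref{languages}}\label{slanguages}

\subsection{From synchronizing words to synchronizing letters}

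Let $K$ be an irreducible regular language. Let $K'\subsetneq K$ be a regular language containing all the letters of $K$. We call the words of $K\setminus K'$ \emph{critical}. A critical word is \emph{minimal} if it has no proper critical factor.

\begin{prop}\label{recode}
Suppose that all critical words are synchronizing in $K$. Then there is an irreducible regular language $\widetilde K\simeq K$ with a non-empty set $Q=Q^{-1}$ of synchronizing letters such that $\widetilde K_Q\subset K'$. Moreover, a word $w\in K'$ lies in $\widetilde K_Q$ whenever $twt'\in K$ for some letters $t,t'$ that occur in no minimal critical word.
\end{prop}

\begin{proof}
A \emph{position} in a word is a factorization $x|y$ of it. We say that a position is \emph{marked} if it lies just after the first letter, or just before the last letter, of an occurrence of a minimal critical word. We shall insert a letter at every marked position.

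\smallskip
\emph{States.} Let $P$ be the set of words of $K$ with no proper critical suffix. Choose a homomorphism $\nu$ to a finite monoid $M$ such that $K$, $K'$, $P$, the set of letters and the set of minimal critical words are unions of fibres. Passing to $M\times M^{\mathrm{op}}$, we may assume that $\nu(w)$ determines $\nu(w^{-1})$. For $x\in K$, set
\[\lambda(x)=\{\nu(s)\ :\ s\in P\text{ is a suffix of }x\}.\]
This set has the following properties.
\begin{enumerate}
\item[(a)] $\lambda(x)$ determines the set of words $y$ with $xy\in K$. Indeed, $xy\in K$ if and only if $sy\in K$ for all suffixes $s\in P$ of $x$, because the longest such suffix is either $x$ or critical.
\item[(b)] If $a$ is a letter and $xa\in K$, then $\lambda(xa)=\{1\}\cup(\lambda(x)\nu(a)\cap\nu(P))$.
\item[(c)] If $x'$ is a critical suffix of $x$, then $\lambda(x)=\lambda(x')$.
\item[(d)] The \emph{state} $(\lambda(x),\lambda(y^{-1}))$ of a position $x|y$ determines whether it is marked. Indeed, the proper factors of a minimal critical word lie in $K'\subset P$.
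\end{enumerate}

\smallskip
\emph{The language $\widetilde K$.} Let $\Theta$ be the finite graph whose vertices are the states of the positions $x|y$ with $xy\in K$ and $x,y$ critical. Whenever $xay\in K$ with $x,y$ critical and $a$ a letter, there is an edge labelled $a$ from the state of $x|ay$ to the state of $xa|y$.

By (a) and (b), applied from both ends, every path of $\Theta$ with label $w$ is the sequence of states along $w$ in some word $xwy\in K$ with $x,y$ critical. By irreducibility, every word of $K$ labels a path. By irreducibility and (c), $\Theta$ is strongly connected. Exchanging the two coordinates of a state reverses paths, inverts their labels and preserves marked vertices. This involution fixes no vertex, by (a), because $xy\in K$ whereas $y^{-1}y\notin K$.

Let $Q$ be the set of marked vertices, regarded as new letters. It is non-empty since $K'\neq K$. Along each path of $\Theta$, write down the edge labels and the marked vertices in the order in which they occur. Let $\widetilde K$ be the set of factors of the resulting words. It is an irreducible regular language, and the letters of $Q$ are synchronizing.

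A critical word has a marked interior position, so $\widetilde K_Q\subset K'$. If $w,t,t'$ are as in the statement, no interior position of $w$ is marked in any extension of $twt'$. Hence $w\in\widetilde K_Q$.

\smallskip
\emph{Equivalence.} A position is interior to at most $|M|$ occurrences of minimal critical words. Indeed, let $s|p$ and $s'|p'$ be two of them. Neither contains the other, so we may assume that $s'$ is shorter than $s$ and $p$ is shorter than $p'$. If $\nu(s)=\nu(s')$, then $s'p$ is a proper critical factor of $s'p'$, which is impossible.

Consequently, in any word of $K$, a factor belonging to $K'$ contains boundedly many marked positions. Each marked interior position comes from an occurrence that crosses one of the two ends of the factor.

Erasing the letters of $Q$ is a surjective local map $\widetilde K\to K$. Consider two paths with the same label $w$. By (c), they are at the same vertex at every position $w_1|w_2$ of $w$ with $w_1$ and $w_2$ critical. The other positions lie in a prefix or a suffix of $w$ belonging to $K'$, where each path has boundedly many marked vertices. So the fibres of the erasing map have bounded diameter. Any section of it is therefore local, and inverts it up to bounded distance.
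\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{languages}]
Let $\mu:A^*\to M$ be the map onto the syntactic monoid of $L$, and let $n(w)$ be the cardinality of $M\mu(w)M$. Since $L$ is closed under inversion, $n(w^{-1})=n(w)$. Passing to a factor cannot decrease $n$. Hence
\[L_i=\{w\in L\ :\ w\text{ has length at most }1,\text{ or }n(w)>i\}\]
is a regular language. We have $L_0=L$, and $L_{|M|}$ consists of words of length at most $1$.

We claim that every $w\in L_i\setminus L_{i+1}$ is synchronizing in $L_i$. Let $xw,wy\in L_i$. Then $n(xw)=n(w)$, so $\mu(w)=a\mu(x)\mu(w)b$ for some $a,b\in M$. Iterate this identity until the power of $a\mu(x)$ is idempotent. That power then fixes $\mu(w)$ on the left, so $\mu(w)=\mu(x'xw)$ for some word $x'$. Thus $\mu(x'xwy)=\mu(wy)$. It follows that $x'xwy$, and hence $xwy$, belongs to $L_i$. This proves the claim.

Since $L$ is infinite, some $L_i$ differs from $L$. Apply Proposition \ref{recode} to $L$ and the first such $L_i$. We obtain an irreducible regular language equivalent to $L$ that has a synchronizing letter. We replace $L$ by this language, and define the $L_i$ anew. Theorem \ref{absorb} now gives $L\simeq L_0\ast F_\infty$.

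Suppose that $L_{i+1}\neq L_i$. The languages $K=L_i\ast F_2$ and $K'=L_{i+1}\ast F_2$ satisfy the hypotheses of Proposition \ref{recode}. The letters of $F_2$ are synchronizing in $K$ and occur in no minimal critical word, so $\widetilde K_Q=K'$. Theorem \ref{absorb}, used for $K$ and for $\widetilde K$, and Corollary \ref{freeing2} give
\[L_i\ast F_\infty\ \simeq\ K\ \simeq\ \widetilde K\ \simeq\ \widetilde K\ast F_\infty\ \simeq\ K'\ast F_\infty\ \simeq\ L_{i+1}\ast F_\infty.\]
Finally, all the letters of $L_{|M|}$ are synchronizing in it. So $L_{|M|}\ast F_\infty\simeq F_\infty$ by Corollary \ref{freeing2}.
\end{proof}

\section{Proof of Theorem \ref{stable}}\label{sstable}

We may assume that $G$ is non-trivial. In this section, all distances refer to the word metric $d$ of paragraph \ref{hyp}.

\subsection{Markers}

Set $\rho=20\delta$ and $\kappa=20\rho$. Choose pairwise non-conjugate maximal cyclic subgroups $C_1,\ldots,C_k$ such that every $g\neq1$ with $|g|\leq2\kappa$ lies in some conjugate $a_gC_ia_g^{-1}$. Let $D=\max|a_g|$. A \emph{line} is a left coset of some $C_i$. Fix an even integer $R\geq10\kappa$ with $R>\Delta(D+1)$.

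\begin{de}
A \emph{marker} is a pair $X=(X^-,X^+)$ of elements of $G$ at distance $R$. Its reverse is $\overline X=(X^+,X^-)$. It is \emph{periodic} if some $g\neq1$ moves both $X^-$ and $X^+$ by at most $2\kappa$, and \emph{aperiodic} otherwise.
\end{de}

\begin{lemme}\label{periodic}
The two ends of a periodic marker lie within $D$ of a common line.
\end{lemme}

\begin{proof}
We may assume that the marker is $(1,u)$. Then $g$ and $g'=u^{-1}gu$ have length at most $2\kappa$ for some $g\neq1$. By malnormality, $a_gC_i=ua_{g'}C_i$ for some $i$.
\end{proof}

The \emph{$r$-shadow} of $X$ is $S_r(X)=\{p\ :\ (p|X^+)_{X^-}\leq r\}$. We say that $X$ \emph{faces} a point $o$ if $(o|X^-)_{X^+}\leq\rho$. We then call $h(X)=d(o,X^-)$ its \emph{depth}. In this case $(o|X^+)_{X^-}\geq R-\rho$. Since $(p|X^-)_o=h(X)-(p|o)_{X^-}$, hyperbolicity gives, for $r\leq\rho$,
\begin{equation}\label{shadow}
\begin{aligned}
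p\in S_r(X)&\ \Longrightarrow\ (p|X^-)_o\geq h(X)-r-\delta,\\
(p|X^-)_o\geq h(X)-r&\ \Longrightarrow\ p\in S_{r+\delta}(X).
\end{aligned}
\end{equation}

\begin{lemme}\label{separation}
Let $X\neq Y$ be aperiodic markers in the same $G$-orbit, both facing $o$, with $h(X)\leq h(Y)$. Suppose that some point $p$ satisfies $(p|X^-)_o\geq h(X)-2\rho$ and $(p|Y^-)_o\geq h(Y)-2\rho$. Then $h(Y)\geq h(X)+10\rho$.
\end{lemme}

\begin{proof}
Suppose not. We have $(X^-|Y^-)_o\geq h(X)-2\rho-\delta$, so $d(X^-,Y^-)\leq14\rho+2\delta$. Since $X$ faces $o$,
\[d(o,X^+)\leq h(X)-R+2\rho\qquad\text{and}\qquad(X^+|X^-)_o\geq h(X)-R,\]
and likewise for $Y$. Hence $(X^+|Y^+)_o\geq h(X)-R-2\delta$, and $d(X^+,Y^+)\leq14\rho+4\delta$. The element taking $X$ to $Y$ contradicts aperiodicity.
\end{proof}

\subsection{Saturating a shadow}

The boundary of a shadow may cut through deeper shadows. We enlarge it slightly to prevent this.

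A \emph{chain based at $o$} from $q_0$ to $q_n$ consists of points $q_0,\ldots,q_n$ and aperiodic markers $X_1,\ldots,X_n$ in a single orbit, with $n\geq0$. The markers must face $o$, have strictly increasing depths, and satisfy $q_{i-1},q_i\in S_\rho(X_i)$.

\begin{de}
Let $Y$ be an aperiodic marker. We denote by $H(Y)$ the set of endpoints of chains based at $Y^+$ that start in $S_0(Y)$ and whose markers are translates of $Y$ of depth greater than $R$.
\end{de}

Clearly $H(gY)=gH(Y)$.

\begin{lemme}\label{chains}
\begin{enumerate}
\item If a chain based at $o$ ends at $p$, then $(p|X_i^-)_o\geq h(X_i)-\rho-3\delta$ for every $i$.
\item $S_0(Y)\subset H(Y)\subset S_{2\delta}(Y)$.
\item Let $X$ be a translate of $Y$ that faces $Y^+$ and has depth greater than $R$. If $H(Y)$ meets $S_{2\delta}(X)$, then $S_\rho(X)\subset H(Y)$.
\end{enumerate}
\end{lemme}

\begin{proof}
(1) We argue by descending induction on $i$. The case $i=n$ follows from \eqref{shadow}. Lemma \ref{separation}, applied with the point $q_i$, gives $h(X_{i+1})\geq h(X_i)+10\rho$. Hence
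\[(p|X_i^-)_o\geq\min\{(p|X_{i+1}^-)_o,\ (X_{i+1}^-|q_i)_o,\ (q_i|X_i^-)_o\}-2\delta\geq h(X_i)-\rho-3\delta.\]

(2) The first inclusion is the case $n=0$. For the second, let $o=Y^+$ and $n\geq1$. The marker $Y$ faces $o$ with depth $R$, and $(q_0|Y^-)_o=R$. One more step of the same induction gives $(p|Y^-)_o\geq R-2\delta$, that is, $p\in S_{2\delta}(Y)$.

(3) Let $o=Y^+$, and take a chain showing that some $p\in S_{2\delta}(X)$ lies in $H(Y)$. If all its depths are less than $h(X)$, we append $X$ to it and reach every point of $S_\rho(X)$. Otherwise let $j$ be the least index with $h(X_j)\geq h(X)$. It suffices to show that $q_{j-1}\in S_\rho(X)$, since we can then use the markers $X_1,\ldots,X_{j-1},X$.

This is clear if $X_j=X$. If not, (1) and Lemma \ref{separation} give $h(X_j)\geq h(X)+10\rho$. Thus
\[(q_{j-1}|X^-)_o\geq\min\{(q_{j-1}|X_j^-)_o,\ (X_j^-|p)_o,\ (p|X^-)_o\}-2\delta\geq h(X)-5\delta,\]
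and \eqref{shadow} gives $q_{j-1}\in S_{6\delta}(X)$.
\end{proof}

\subsection{Accepted markers}

We say that a pair $(x,z)$ \emph{accepts} an aperiodic marker $Y$ if $x\in H(Y)$ and $z\in H(\overline Y)$. This holds if and only if $(z,x)$ accepts $\overline Y$. By Lemma \ref{chains}(2), every aperiodic marker whose ends occur in order on a geodesic from $x$ to $z$ is accepted.

Since $G$ is torsion-free, it acts freely on unordered pairs of distinct elements. We can therefore choose equivariantly a \emph{midpoint} $m(Y)=m(\overline Y)$ at distance $R/2$ from both ends of $Y$.

\begin{lemme}\label{accepted}
\begin{enumerate}
\item If $(x,z)$ accepts $Y$, then every geodesic from $x$ to $z$ passes within $5\delta$ of $Y^-$, $m(Y)$ and $Y^+$, in this order.
\item If $(x,z)$ accepts $Y$ and $X\neq Y$, and $X$ is a translate of $Y$ or $\overline Y$, then $d(m(X),m(Y))\geq\kappa/2$.
\item Given $x,y,z$, each orbit contains at most one marker $Y$ with $d(z,Y^-)\leq(x|y)_z$ that is accepted by $(x,z)$ but not by $(y,z)$.
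\end{enumerate}
\end{lemme}

\begin{proof}
(1) By Lemma \ref{chains}(2), $Y$ faces $z$ and $x\in S_{2\delta}(Y)$. So \eqref{shadow} gives $(x|z)_{Y^-}\leq3\delta$, and similarly $(x|z)_{Y^+}\leq3\delta$. At $m=m(Y)$ we have $(Y^-|Y^+)_m=0$, whereas $(x|Y^-)_m$ and $(z|Y^+)_m$ are at least $R/2-2\delta$. Hence $(x|z)_m\leq2\delta$. The order follows from $x\in S_{2\delta}(Y)$.

(2) Otherwise, (1) shows that $d(X^-,Y^-)$ and $d(X^+,Y^+)$ are at most $\kappa/2+40\delta\leq\kappa$. If $X=gY$, this contradicts aperiodicity. If $X=g\overline Y$, then $g\neq1$ since $R>\kappa$. In that case $g^2\neq1$ moves both ends of $Y$ by at most $2\kappa$, which is again a contradiction.

(3) Let $X\neq Y$ be two such markers, with $d(z,X^-)\geq d(z,Y^-)$. Lemma \ref{separation}, with base point $z$ and $p=x$, gives $d(z,X^-)\geq d(z,Y^-)+10\rho$. By (1), a geodesic from $z$ to $x$ passes within $5\delta$ of $Y^+$, $X^+$ and $X^-$, in this order. So $(Y^+|X^-)_{X^+}\leq15\delta$ and $d(Y^+,X^-)>R$. Since $x\in H(Y)\cap S_{2\delta}(X)$, Lemma \ref{chains}(3) gives $S_\rho(X)\subset H(Y)$. On the other hand,
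\[(y|X^-)_z\geq\min\{(y|x)_z,(x|X^-)_z\}-\delta\geq d(z,X^-)-4\delta.\]
By \eqref{shadow}, $y\in S_{5\delta}(X)\subset H(Y)$. So $(y,z)$ accepts $Y$, a contradiction.
\end{proof}

\subsection{Construction of the representatives}

The \emph{type} of a marker is the orbit of the unordered pair of its ends. There are finitely many types, and we fix an order on them. Given $(x,z)$, go through the types in this order. \emph{Retain} an accepted marker if its midpoint is at distance at least $\kappa/2$ from the midpoints of all retained markers of earlier types. This decision depends only on the accepted markers within a uniformly bounded distance.

Let $P(x,z)=P(z,x)$ consist of $x$, $z$ and the retained midpoints. By Lemma \ref{accepted}, these midpoints are $\kappa/2$-separated, and lie within $5\delta$ of a geodesic $\gamma$ from $x$ to $z$. They are also at distance at least $\kappa/2$ from $x$ and $z$. So $P(x,z)$ has a well-defined order along $\gamma$. This is the order of increasing distance from $x$, and of decreasing distance from $z$. We call a pair of consecutive points a \emph{gap}.

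\begin{lemme}\label{gaps}
If $(p,p')$ is a gap with $d(p,p')>4R$, then $p$ and $p'$ lie within $D_1=D+2R$ of a common line.
\end{lemme}

\begin{proof}
Let $\gamma(t)$ and $\gamma(t')$ be vertices within $5\delta$ of $p$ and $p'$. For $t+R\leq s\leq t'-2R$, the marker $(\gamma(s),\gamma(s+R))$ is periodic. Otherwise it would be accepted, and a retained midpoint within $\kappa/2$ of its own would lie between $p$ and $p'$. By Lemma \ref{periodic}, its ends lie within $D$ of a line. The lines for $s$ and $s+1$ coincide, because $R>\Delta(D+1)$.
\end{proof}

In each of the finitely many lines within $D_1$ of $1$, fix a base point. Let $\ell_0>\max\{4R,\Delta(D_1)\}$ be a large constant. We associate a word $\tau(g)$ to each element $g=p^{-1}p'$ arising from a gap.
\begin{itemize}
\item If $|g|\leq\ell_0$, then $\tau(g)$ is a single letter $[g]$, with $[g]^{-1}=[g^{-1}]$.
\item If $|g|>\ell_0$, we call the gap \emph{long}. There is a unique line $\Lambda$ within $D_1$ of both $1$ and $g$. Let $a$ and $b$ be the base points of $\Lambda$ and $g^{-1}\Lambda$. Then $g=ac^nb^{-1}$, where $n>0$ and $c$ generates some $C_i$. We set
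\[\tau(g)=e_{a,c}\ \underline{c}^{\,n}\ e_{b,c^{-1}}^{-1},\]
where $e_{a,c}$ and $\underline c$ are further letters, with $\underline c^{\,-1}=\underline{c^{-1}}$.
\end{itemize}
These letters and their inverses form a finite alphabet $A$. Define $\pi$ by $\pi([g])=g$, $\pi(\underline c)=c$ and $\pi(e_{a,c})=a$. Let $\sigma(g)$ be the concatenation of the words of the successive gaps of $P(1,g)$. Then $\pi\circ\sigma=\mathrm{id}$.

\begin{proof}[Proof of Theorem \ref{stable}(1) and (2)]
We have $\tau(g^{-1})=\tau(g)^{-1}$, and so $\sigma(g^{-1})=\sigma(g)^{-1}$. If $g$ and $g'$ come from successive gaps, then $(g^{-1}|g')_1\leq15\delta$ and $g^{-1}\neq g'$. For $\ell_0$ large enough, this prevents $\tau(g^{-1})$ and $\tau(g')$ from beginning with the same letter. So the words of $\sigma(G)$ are reduced. The paths are uniform quasi-geodesics, because the points of $P(x,z)$ advance along $\gamma$ and lines are uniform quasi-geodesics. This proves (1).

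Let $\alpha$ and $\alpha'$ be initial subpaths of $\omega(z,x)$ and $\omega(z,y)$ that end within $r$ of each other. In what follows, bounds depend only on $r$ and $G$. Both subpaths lie in a bounded neighbourhood of the ball of centre $z$ and radius $(x|y)_z$. Apply Lemma \ref{accepted}(3), and then apply it again with $x$ and $y$ exchanged. The markers accepted by $(x,z)$ and by $(y,z)$ near these subpaths are the same, with boundedly many exceptions. Retention has bounded range. Hence the points of $P(z,x)$ along $\alpha$ and those of $P(z,y)$ along $\alpha'$ are the same, with boundedly many exceptions. The common points occur in the same order.

The two paths agree along each common gap. What remains is a bounded number of pairs of subpaths that fellow travel. Apart from boundedly many edges, each of these subpaths consists of boundedly many runs $\underline c^{\,n}$ along lines. Two runs that fellow travel for long enough lie on the same line and have the same direction. They therefore share all but boundedly many of their edges along that stretch. This proves (2).
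\end{proof}

\begin{proof}[Proof of Corollary \ref{cylinders}]
Let $\theta$ bound the Hausdorff distance between $\omega(x,y)$ and any geodesic from $x$ to $y$. Let $C(x,y)$ be the $\theta$-neighbourhood of $\omega(x,y)$. Apply (2) to initial subpaths of $\omega(z,x)$ and $\omega(z,y)$ that end near the centre of the triangle $xyz$. In the ball of centre $z$ and radius $(x|y)_z$, the two cylinders can differ only near a deleted edge or near that centre.
\end{proof}

\subsection{Regularity}

We first show that only a finite amount of information passes through a given point.

\begin{lemme}\label{finitetype}
For every integer $r$ there is an equivalence relation $\approx_r$ on $G$, with finitely many classes and refining $\sim_r$, that has the following property. If $z\approx_rz'$ and $Y$ is an aperiodic marker with $(Y^+|z)_1<r$, then $z\in H(Y)$ if and only if $z'\in H(Y)$.
\end{lemme}

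\begin{proof}
A \emph{tail} is a chain based at a point $o$, from a point $q$ to a point $z$, such that $(o|z)_1<r$ and all depths exceed $|o|+R$. Let $p$ be $q$, or the end $Z^-$ of a marker $Z$ of the tail. Lemma \ref{chains}(1) and \eqref{shadow} give $(p|z)_o\geq|o|-r$. Since also $(1|z)_o>|o|-r$, we obtain $(o|p)_1\leq r+\delta$. Thus
\begin{equation}\label{tail}
(o|q)_1\leq r+\delta\qquad\text{and}\qquad(o|Z^\pm)_1\leq r+\delta+R.
\end{equation}

Let $\ell$ be large in terms of $r$, and let square brackets denote classes for $\sim_\ell$. Let $E(z)$ be the set of triples $(\mathcal O,[o],[q])$, where $\mathcal O$ is an orbit of markers and some tail based at $o$ goes from $q$ to $z$ with markers in $\mathcal O$. Declare that $z\approx_rz'$ if $z\sim_\ell z'$ and $E(z)=E(z')$.

Suppose that $z\in H(Y)$, and let $o=Y^+$. Take a chain showing this, and let $X_1,\ldots,X_j$ be its markers of depth at most $|o|+R$. The rest of the chain is a tail from $q=q_j$ to $z$. So there is a tail based at some $o'\sim_\ell o$, from some $q'\sim_\ell q$ to $z'$, with markers in the same orbit. By \eqref{tail}, each of its markers $Z$ satisfies
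\[d(o,Z^\pm)-|o|=d(o',Z^\pm)-|o'|.\]
It is therefore also a tail based at $o$.

Let $X=X_j$, or $X=Y$ if $j=0$. By Lemma \ref{chains}, $X^-$ lies within $2\rho$ of a geodesic from $o$ to $z$. Since $d(o,X^-)\leq|o|+R$, both ends of $X$ lie within a distance bounded in terms of $r$ of a geodesic from $o$ to $1$. By \eqref{tail}, the products $(q|X^\pm)_1$ are bounded in terms of $r$, so we may assume that they are less than $\ell$. Then $d(q',X^\pm)-|q'|=d(q,X^\pm)-|q|$, and $q'$ lies in the same shadows of $X$ as $q$. Following $X_1,\ldots,X_j$ by the new tail shows that $z'\in H(Y)$. The converse is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}(3)]
Choose $r$ large compared with all the constants of the construction, and then $r'$ large compared with $r$. For a factorization $w_1w_2\in\sigma(G)$, set $x=\pi(w_1)^{-1}$ and $z=\pi(w_2)$. The path $\omega(x,z)$ passes through $1$ between $w_1$ and $w_2$. The \emph{colour} of the factorization records the $\approx_r$-classes of $x$ and $z$, the last $r'$ letters of $w_1$, and the first $r'$ letters of $w_2$. A word shorter than $r'$ is recorded in full.

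We claim that if $w_1w_2$ and $w'_1w'_2$ have the same colour, then $w_1w'_2\in\sigma(G)$. Granting this, the set of continuations of a word $w_1$ is determined by the set of colours of the factorizations beginning with $w_1$. There are finitely many colours, so the Myhill--Nerode theorem gives (3).

Let $x',z'$ be the endpoints for $w'_1w'_2$. The product $(x|z')_1=(x|z)_1$ is uniformly bounded. By Lemma \ref{finitetype}, $(x,z')$ and $(x,z)$ accept the same markers within $r/2$ of a geodesic $[x,1]$. Also, $z=z'$ if $|z|<r$. Hence $P(x,z')$ and $P(x,z)$ agree within $r/4$ of $[x,1]$. Likewise, $P(x,z')$ and $P(x',z')$ agree within $r/4$ of $[1,z']$. These two regions cover $P(x,z')$.

Suppose that $P(x,z)$ has a point $p$ with $|p|\leq r/4$. Then $p$ lies in all three sets, and $\omega(x,z')$ follows $\omega(x,z)$ up to $p$ and $\omega(x',z')$ afterwards. These two paths coincide between $1$ and $p$, by the choice of $r'$. So the label of $\omega(x,z')$ is $w_1w'_2$.

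Otherwise both factorizations occur deep inside long gaps, which run along the same line in the same direction. Then $P(x,z')$ consists of the points of $P(x,z)$ before the first of these gaps and the points of $P(x',z')$ after the second. The new gap is long and runs along that same line. So the label is again $w_1w'_2$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{smain}

Let $G$ be non-elementary, and let $\pi$ and $\sigma$ be given by Theorem \ref{stable}. The set $L$ of factors of words of $\sigma(G)$ is a regular language. We write $u\doteq v$ if the words $u$ and $v$ differ by a bounded number of edits.

\begin{lemme}\label{section}
\begin{enumerate}
\item If $g$ lies within $r$ of a geodesic from $1$ to $gh$, then $\sigma(gh)\doteq\sigma(g)\sigma(h)$, with a bound depending only on $r$.
\item $w\doteq\sigma(\pi(w))$ for every $w\in L$.
\item $\sigma:G\to F(A)$ is a coarse homomorphism.
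\end{enumerate}
\end{lemme}

\begin{proof}
(1) Cut $\omega(1,gh)$ at a vertex near $g$. Apply Theorem \ref{stable}(2) to the first part and to the reverse of the second part.

(2) Let $w$ label the subpath from $v$ to $v'$ of $\omega(x,z)$. Theorem \ref{stable}(2), applied from $x$, shows that $w\doteq w'$, where $w'$ labels a terminal subpath of $\omega(x,v')$ starting near $v$. Applied from $v'$, it shows that $w'\doteq\sigma(v^{-1}v')$.

(3) Using a centre of the triangle with vertices $1,g,gh$, write $g=ab$, $h=b^{-1}c$ and $gh=ac$, so that (1) applies to all three products. Since $\sigma(b^{-1})=\sigma(b)^{-1}$, the distance $\db(\sigma(gh),\sigma(g)\sigma(h))$ is bounded. It follows that $\sigma$ is bounded on the conjugates of the generators of $G$, and hence coarsely Lipschitz.
\end{proof}

\begin{lemme}\label{irreducible}
There is an infinite irreducible regular language $L'\subset L$ such that every word of $L$ is within bounded $\db$-distance of $L'$.
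\end{lemme}

\begin{proof}
Take a finite labelled graph, with $k$ vertices, whose paths read exactly the words of $L$. Let $L'$ be the set of factors of labels of closed paths. Equivalently, $u\in L'$ if and only if words of $L$ contain arbitrarily many disjoint copies of $u$. So $L'$ is a regular language, and it is infinite because $L$ is.

There is a constant $r$ such that, for all $g,h\in G$, some $s$ with $|s|\leq r$ satisfies $(g^{-1}|sh)_1\leq r$. Otherwise, a limit of counterexamples would give points $\xi,\eta\in\partial G$ with $s\eta=\xi$ for all $s\in G$, contrary to $G$ being non-elementary. By Lemma \ref{section}, there is therefore $N$ such that the concatenation of any two words of $L$ is within $N$ edits of a word of $L$.

Let $u,v\in L'$ be non-empty. Choose $U,V\in L$ containing more than $2(k+1)N$ disjoint copies of $u$ and $v$ respectively. The word $(UV)^{k+1}$ is within $2(k+1)N$ edits of a word of $L$. These edits leave intact a copy of $u$ in each $U$ and a copy of $v$ in each $V$. Along a path reading the edited word, two of these $k+1$ copies of $u$ begin at the same vertex. The closed path between them reads $u$ and later $v$. So $L'$ is irreducible.

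Finally, a path changes strongly connected component fewer than $k$ times. So every word of $L$ consists of at most $k$ words of $L'$, separated by single letters. Joining these words by connecting words of bounded length gives a word of $L'$ at bounded distance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G$ be non-elementary. By Lemma \ref{irreducible}, there is a map $\sigma':G\to L'$ at bounded distance from $\sigma$. By Theorem \ref{languages}, there are local maps $f:L'\to F_\infty$ and $f':F_\infty\to L'$ that are inverse up to bounded distance. Since $A$ is finite, $\pi$ is Lipschitz. Lemmas \ref{local} and \ref{section}(3) show that
\[\Phi=f\circ\sigma':G\to F_\infty\qquad\text{and}\qquad\Psi=\pi\circ f':F_\infty\to G\]
are coarse homomorphisms. They are inverse up to bounded distance, by Lemma \ref{section}(2) and because $\pi\circ\sigma=\mathrm{id}$.

In both groups, non-trivial conjugacy classes are infinite, so the $\db$-balls of radius $1$ are infinite. Join $g\in G$ to $w\in F_\infty$ when $\db(\Phi(g),w)\leq C$. For $C$ large, every vertex of this bipartite graph has infinitely many neighbours. Lemma \ref{matching} gives a bijection at bounded distance from $\Phi$, which is again a coarse isomorphism. A bijective quasi-isometry between spaces with integer-valued metrics is bi-Lipschitz. This proves the last assertion of the theorem, and $(4)\Rightarrow(3)$ follows.

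The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are immediate. For $(1)\Rightarrow(4)$, it remains to distinguish the trivial group, $\mathbb Z$ and $F_\infty$. Only the first is bounded. If $a,b$ are distinct basis elements of $F_\infty$, bi-invariance and abelianization show that $(m,n)\mapsto a^mb^n$ is an isometric embedding of $\mathbb Z^2$ with its $\ell^1$-metric. So $F_\infty$ is not quasi-isometric to $\mathbb Z$.
\end{proof}

\end{document}
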